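# Polynomially Many Passes for Estimating Matching Size in Semi-Streaming Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Suppose there are $N$-vertex Ruzsa–Szemerédi graphs with $N^{\beta}$ induced matchings of linear size. Assadi and Sundaresan showed that a semi-streaming $(1-\varepsilon)$-approximation of the *size* of a maximum bipartite matching then needs $\Omega(\log(1/\varepsilon)/\log(1/\beta))$ passes. We prove a lower bound of
$$\Omega\Big(\beta\cdot\min\Big\{(1/\varepsilon)^{c},\ \frac{\log n}{(\log\log n)^3}\Big\}\Big)$$
passes, for a constant $c>0$. Under their hypothesis $\beta=\Omega(1)$, the pass complexity for constant $\varepsilon$ is therefore $(1/\varepsilon)^{\Theta(1)}$. With no hypothesis, the bound is polynomial in $1/\varepsilon$ from $\varepsilon=1/\mathrm{poly}(\log\log n)$ down to $\varepsilon=1/\mathrm{poly}(\log n)$, where it reaches $(\log n)^{1-o(1)}$.

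## 1 Introduction

A semi-streaming algorithm makes passes over the edges of an $n$-vertex graph using $n\cdot\mathrm{polylog}(n)$ bits of memory. It can compute a $(1-\varepsilon)$-approximate maximum bipartite matching in $O(1/\varepsilon^2)$ passes [ALT21] or in $O(\log n/\varepsilon)$ passes [AG18]. The known multi-pass lower bounds are much smaller:

- Deciding whether a perfect matching exists needs $\Omega(\log n/\log\log n)$ passes [GO13]; see also [CKP+21].
- Outputting the *edges* of a $(1-\varepsilon)$-approximate matching needs $\Omega(\log(1/\varepsilon))$ passes for constant $\varepsilon$. This unconditional result of Liu, Naidu, Nguyen and Sundaresan [LNNS26] extends a two-pass bound of Konrad and Naidu [KN24].
- Estimating the *size* needs $\Omega(\log(1/\varepsilon)/\log(1/\beta))$ passes, by Assadi and Sundaresan [AS23]. Here $\beta$ is any exponent for which Ruzsa–Szemerédi (RS) graphs with $N^\beta$ induced matchings of size $\Theta(N)$ exist.

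We study size estimation. A lower bound for it also applies to outputting the edges.

### 1.1 Our Contribution

One can always take $\beta=\Omega(1/\log\log n)$ [FLN+02, GKK12], and we assume in this section that $\beta$ is at least this large.

> **Result 1** (formalized in Theorem 1). Every randomized semi-streaming algorithm that $(1-\varepsilon)$-approximates the size of a maximum bipartite matching makes
> $$\Omega\Big(\beta\cdot\min\Big\{(1/\varepsilon)^{c},\ \frac{\log n}{(\log\log n)^3}\Big\}\Big)$$
> passes. The constant $c>0$ depends only on the relative size of the induced matchings.

This has two consequences.

1. **Under the hypothesis $\beta=\Omega(1)$ of [AS23]**, every small constant $\varepsilon$ requires $(1/\varepsilon)^{\Omega(1)}$ passes. This is exponentially more than their bound, and matches [ALT21] up to the exponent.
2. **Unconditionally**, $\Omega(\min\{\varepsilon^{-c}/\log\log n,\ \log n/(\log\log n)^4\})$ passes are required. At $\varepsilon=(\log n)^{-1/c}$ this is $(\log n)^{1-o(1)}$, where [AS23] gives $\Omega(\log\log n/\log\log\log n)$.

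**What we do not prove.** For constant $\varepsilon$ we still need the hypothesis on $\beta$. Our exponent $c$ is far from the exponent $2$ of the upper bound. Our bound stops growing slightly below $\log n$, so [AS23] remains stronger for polynomially small $\varepsilon$. For constant $\beta$, we rule out $p$-pass algorithms with space $n^{1+\Omega(1/(p\log p))}$, while the space exponent in [AS23] does not decay with $p$.

### 1.2 Our Techniques

The construction of [AS23] hides the choice of an induced matching recursively, and loses a constant factor in $\varepsilon$ with each pass. We instead use a tree of pointers to induced matchings, of which an algorithm can uncover one level per pass. Such hierarchies come from [KN24, AKNS24, LNNS26], and our induction over levels is close to the second proof in [LNNS26].

The matching instances in [KN24, LNNS26] also lose a constant factor per level, and their matching size is easy to estimate. We remove the loss with *routers*, layered graphs that we build from any RS graph and that give up only a small fraction of their vertices. We make estimation hard by encoding every pointer, and the final answer, in a pointer chasing problem with parities. That problem is a two-party relative of gap cycle counting [VY11, AKSY20, AN21].

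## 2 Main Result

An **$(r,t)$-RS graph** is a bipartite graph with sides $L,R$ of size $N$ whose edges are partitioned into induced matchings $M_1,\dots,M_t$ of size $r$. We write $L_j\subseteq L$ and $R_j\subseteq R$ for the endpoints of $M_j$. Logarithms are in base $2$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Suppose an $(r,t)$-RS graph exists with $r=\alpha N$ and $t=N^\beta$, where $\alpha,\beta\in(0,1]$. For an integer $p\ge1$, put*
$$Q=\frac{2p}{\alpha\beta},\qquad \varepsilon=Q^{-C\log(2/\alpha)},\qquad \kappa=\frac{Cp\log Q}{\alpha}.$$
*Assume $t\ge\varepsilon^{-C}$, and let $n$ be even with $N^\kappa\le n\le N^{2\kappa}$. Consider a $p$-pass algorithm that distinguishes, with probability at least $2/3$, $n$-vertex bipartite graphs with a perfect matching from those whose matchings have size at most $(1-\varepsilon)n/2$. Then it uses more than $n\,t^{1/4}\ge n^{1+\beta/(8\kappa)}$ bits of space.*

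To derive Result 1, let $\alpha$ be constant and $c=1/(C\log(2/\alpha))$. Let $p$ be a small constant times the claimed bound; if this is below $1$ there is nothing to prove. The gap in Theorem 1 then exceeds the given accuracy parameter and is at least $1/\mathrm{polylog}(n)$. Also
$$\log t\ge\frac{\beta\log n}{2\kappa}=\Omega\big((\log\log n)^2\big).$$
So the assumption on $t$ holds, and $nt^{1/4}$ exceeds semi-streaming space.

The graphs of [GKK12] exist for all large $N$, so the unconditional bound holds for all large $n$. Constant $\alpha,\beta$ for infinitely many $N$ give the bound for constant $\varepsilon$ and infinitely many $n$.

### 2.1 Ingredient I: Parity Chasing

Let $b$ be a multiple of $4$, let $m=b^2$, and let $D=4d$.

**Problem 1 (Parity Chasing of size $m$).** There are $D$ *steps*. Step $i$ has a permutation $\sigma_{i,u}$ of $[b]$ for each *row* $u\in[b]$. It permutes the *positions* $[b]^2$ by
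$$(u,v)\mapsto(\sigma_{i,u}(v),\,u).$$
We call $(i,u,v)$ a *cell*, and $\sigma_{i,u}(v)$ its *value*.

The steps form $2d$ consecutive *blocks* of two steps. Bob holds the odd blocks and Alice holds the even ones. In the first step of each of Alice's blocks, she also holds a *mask bit* for every cell.

The *tokens* are the $m/4$ positions $(u,v)$ with $v\le b/4$. A token visits one cell in each step. Its *parity* is the XOR of the $d$ mask bits on this trajectory.

Let $\mu_\emptyset$ be the uniform distribution on inputs. For $z\in\{0,1\}^{m/4}$, let $\mu_z$ be $\mu_\emptyset$ conditioned on the vector of parities being $z$.

For a protocol $\Pi$, write $\Pi(\mu)$ for the joint law of its public coins and transcript on inputs from $\mu$. Write $\mathrm{IC}_\mu(\Pi)$ for its internal information cost, and $\|\cdot\|$ for total variation distance.

**Theorem 2.** *Let $q,\Lambda\ge1$ be integers, let $d=100q\Lambda^2$ and $T\ge(100d)^4$, and suppose $T^2\le m\le T^\Lambda$. For every protocol $\Pi$ with at most $q$ messages, every $z$, and each $\mu\in\{\mu_z,\mu_\emptyset\}$,*
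$$\|\Pi(\mu_z)-\Pi(\mu_\emptyset)\|\le\frac{16qT}{m}\big(\mathrm{IC}_\mu(\Pi)+2q\big).$$

### 2.2 Ingredient II: Routers

**Definition 2.1.** A **router** is a layered directed graph with first layer $X$ and last layer $Y$. Its edges are partitioned into paths from $X$ to $Y$, called *lines*, and each line has a *color* in $[t]$. For some number $g$ and every color $j$:

1. There are exactly $g$ lines of color $j$, and they are vertex-disjoint. Their starts form a set $X_j$ and their ends form a set $Y_j$.
2. Every path from $X_j$ to $Y_j$ is a line of color $j$.

**Theorem 3.** *Suppose an $(\alpha N,t)$-RS graph exists. For every integer $h\ge1$ and every $\eta\in(0,1/2]$, there is a router whose lines have $2^h$ edges, with*
$$g\ge(1-\eta)|Y|,\qquad N\le|Y|\le N^{h+O(\log(1/\eta)/\alpha)}.$$
*Each layer has at most $K|Y|$ vertices, where $K=(2/\alpha)^{O(h+\log(1/\eta))}$.*

## 3 Proof Outline

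We build a directed network and count vertex-disjoint paths in it. The network has two parts.

The **core** contains one Parity Chasing instance, whose parities are all $1$ or all $0$. Its rows are divided among the leaves of a tree of depth $p$. Each leaf stores its rows among $t-1$ decoys, using the RS graph. A pointer in $[t]$ says which of the $t$ tables at that leaf is real.

The **selector** sends flow through the core vertices that the real tables do not use, which disables the decoys. Each internal tree node is a router, and its pointer picks a color. Each line of that color leads to a child and carries a Parity Chasing instance encoding the child's pointer. Paths that stray from these lines reach only an $\eta$ fraction of the children, so the losses over the $p$ levels add up to $p\eta$.

An algorithm that does not know the pointers at one level must divide its memory among $t$ colors. By Theorem 2, it then learns almost none of the pointers at the next level. After $p$ passes it has little information about the real core tables, and Theorem 2 applies once more.

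## 4 Preliminaries

Streaming algorithms have unbounded computation and free random bits. The order of the stream is the same in every pass.

For inputs $(A,B)\sim\mu$, public coins $\mathsf R$ and transcript $\mathsf M$, we define
$$\mathrm{IC}_\mu=I(A;\mathsf M\mid B,\mathsf R)+I(B;\mathsf M\mid A,\mathsf R).$$
We use the rectangle property: the inputs that produce a given transcript of a deterministic protocol form a product set.

**Fact 4.1** (hypercontractivity; see [KKL88, GKK+07]). *If $\mathcal X\subseteq\{0,1\}^k$ has density $\gamma$ and $0<\lambda\le1$, then*
$$\sum_{V\subseteq[k]}\lambda^{|V|}\Big(\mathop{\mathbb E}_{x\in\mathcal X}(-1)^{\sum_{i\in V}x_i}\Big)^2\le\gamma^{-2\lambda}.$$

**Fact 4.2** (superconcentrators [Val76, Pip77]). *For every $N$ there is a directed acyclic graph of size $O(N)$, with $N$ sources and $N$ sinks, in which any $k$ sources can be joined to any $k$ sinks by $k$ vertex-disjoint paths.*

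**Fact 4.3** (direct sum [BBCR10]). *Let $\Pi$ communicate $s$ bits on independent pairs $(A_i,B_i)\sim\mu_i$. Let $\Pi^i$ be the following protocol on the $i$-th pair: publicly sample $A_{<i},B_{>i}$, privately sample the remaining inputs from their conditional laws, and run $\Pi$. Then $\sum_i\mathrm{IC}_{\mu_i}(\Pi^i)\le2s$.*

Indeed, independence gives $I(A_i;\mathsf M\mid A_{<i},B_{\ge i},\mathsf R)\le I(A_i;\mathsf M\mid A_{<i},B,\mathsf R)$. These terms sum to at most $s$ by the chain rule, and Bob's terms are symmetric.

## 5 The Parity Chasing Problem

We first prove a communication bound, with the parameters of Theorem 2.

**Lemma 5.1.** *Let $\Pi$ be a deterministic protocol with at most $2q$ fixed-length messages and at most $s=\lfloor m/T\rfloor$ bits in total. Then $\|\Pi(\mu_z)-\Pi(\mu_\emptyset)\|\le m^{-2}$.*

The assumptions give $s\ge b\ge T\ge(100d)^4$. In particular, $2^{-s}$ and $Db\,e^{-b/8}$ are both at most $m^{-4}$.

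### 5.1 Part One: Reduction to One Token

Order the tokens. Let $\mu^{(a)}$ be $\mu_\emptyset$ conditioned on the first $a$ parities agreeing with $z$. We compare $\mu^{(a-1)}$ with $\mu^{(a)}$.

Distinct tokens visit distinct cells, so under $\mu_\emptyset$ the parities are uniform and independent of the permutations. Thus the permutations are uniform in every $\mu^{(a)}$. Moreover, the trajectories and mask bits of the first $a-1$ tokens have the same law in $\mu^{(a-1)}$ and $\mu^{(a)}$. Fix them, and call all other cells *free*.

We may assume that these tokens use at most $b/2$ cells in each row of each step. To see this, condition on the steps before step $i$. In step $i$, the rows independently send at most one token each to a given row of step $i+1$, and the expected total is $b/4$. By Hoeffding's inequality, the assumption fails with probability at most $Db\,e^{-b/8}\le m^{-4}$.

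Let $\nu$ be the resulting conditional law of $\mu^{(a-1)}$. It is uniform on a product of a set of Alice's inputs and a set of Bob's inputs. Let $\chi=\pm1$ encode the parity of token $a$. The conditional law of $\mu^{(a)}$ has density $1+\chi$ or $1-\chi$ with respect to $\nu$. So the two transcript laws are at distance
$$\tfrac12\,\mathbb E_\nu\big|\mathbb E_\nu[\chi\mid\mathsf M]\big|.\tag{1}$$
All probabilities in the next two parts are under $\nu$.

### 5.2 Part Two: Most of the Trajectory Stays Random

We use density-restoring partitions [GPW17], which were applied to pointer chasing in [MYZ24].

A *restriction* $\varphi$ assigns values to $|\varphi|$ free cells of one player. We identify it with the corresponding event and require $\nu(\varphi)>0$. Partition any set of that player's inputs as follows. While the remaining set $\mathcal A$ is nonempty, choose by a fixed rule an inclusion-maximal $\varphi$ with
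$$\nu(\varphi\mid\mathcal A)\ge2^{|\varphi|/D}\,\nu(\varphi),$$
and remove the *part* $P=\mathcal A\cap\varphi$. The empty restriction always satisfies this inequality. By maximality, every restriction $\psi$ on other cells satisfies
$$\nu(\psi\mid P)\le2^{|\psi|/D}\,\nu(\psi\mid\varphi).\tag{2}$$
Also $2^{|\varphi|/D}\le1/\nu(\mathcal A)$. Hence the parts with $|\varphi|>2sD$, which we call *large*, have total measure at most $2^{-2s}$.

After each message, partition both sides of the current rectangle in this way, and consider the two parts containing the actual inputs. There are at most $2^s$ rectangles, so each of these two parts is large with probability at most $2^{-s}$.

A free cell is *marked* if its owner's current restriction fixes it or fixes more than $b/4$ cells of its row. If neither part is large, at most $16sD$ cells are marked. A block is *touched* if token $a$ visits a marked cell in it.

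**Claim 5.2.** *With probability at least $1-8qm^{-4}$, at most $16q\Lambda$ of Bob's blocks are touched at the end of the protocol.*

*Proof.* Fix a time, and condition on the rectangle and on two parts that are not large. Let $\nu'$ be $\nu$ conditioned only on their two restrictions. A trajectory specifies the values of $D$ cells. By (2), its probability is at most twice its probability under $\nu'$.

Under $\nu'$ the steps are independent, and an unmarked free cell has a value that is uniform among at least $b/4$ possibilities. Call step $i\ge3$ an *entry* if the token's cell is marked at step $i$ and unmarked at steps $i-2$ and $i-1$. The position at step $i$ is the pair of values read at those two steps. So, given the trajectory through step $i-3$, an entry at step $i$ has probability at most
$$16sD\cdot(4/b)^2\le256D/T.$$
Entries are at least three steps apart. Hence $8\Lambda$ or more entries occur with $\nu'$-probability at most
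$$(256D^2/T)^{8\Lambda}\le T^{-4\Lambda}\le m^{-4}.$$

Take a union bound over the messages. Except with probability $2q(2\cdot2^{-s}+2m^{-4})\le8qm^{-4}$, there are fewer than $8\Lambda$ entries at all times. Assume this holds.

Every maximal run of touched blocks contains an entry, unless it starts at the first block. So there are always at most $8\Lambda$ runs. Owners alternate within a run, so the two players' numbers of touched blocks always differ by at most $8\Lambda$. Both numbers start at zero. A message leaves the receiver's part unchanged, and hence also the receiver's number. Thus each message raises the larger number by at most $8\Lambda$. ∎

### 5.3 Part Three: The Parity Is Unbiased

Condition on the transcript and on Alice's permutations. The free mask bits are now uniform on some set $\mathcal X$ and independent of Bob's input.

For any fixed permutations of both players, the transcripts partition the mask assignments into at most $2^s$ sets. So $\mathcal X$ has density at least $2^{-2s}$, except with probability $2^{-s}$. Assume that it does.

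Consider tuples of $d$ free masked cells, one from each of Alice's blocks. Call a tuple *heavy* if the XOR of its mask bits, written as $\pm1$, has mean at least $m^{-4}$ in absolute value over $\mathcal X$. By Fact 4.1 with $\lambda=1/(2s)$, there are at most $4(2s)^dm^8$ heavy tuples.

Condition also on Bob's final part. Given Alice's permutations, a tuple is visited by at most one trajectory of token $a$, since the position after each of Bob's blocks records both values read in that block. If this trajectory touches at most $16q\Lambda$ of Bob's blocks, then (2) bounds its probability by $2(16/m)^{d-16q\Lambda}$. So the probability of following such a trajectory through a heavy tuple is at most
$$8(32/T)^d\,m^{8+16q\Lambda}\le8\,T^{-d/2}m^{8+16q\Lambda}\le8\,m^{8-34q\Lambda}\le m^{-4}.$$

If the visited tuple is not heavy, then $|\mathbb E[\chi\mid\mathsf M,\text{all permutations}]|<m^{-4}$. Together with Claim 5.2, this gives
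$$\mathbb E\big|\mathbb E[\chi\mid\mathsf M]\big|\le(8q+3)m^{-4}.$$
Now use (1), add the error $m^{-4}$ from Part One, and sum over the $m/4$ tokens. The total is at most $m^{-2}$, which proves Lemma 5.1. ∎

### 5.4 Putting Everything Together: Proof of Theorem 2

We compress each message with the sampling method of Braverman and Rao [BR11]. Let $k=\lfloor m/(8qT)\rfloor\ge m/(16qT)$.

Consider a message with values in a finite set $\mathcal M$. Let $P$ be its law given the sender's input, the public coins and the earlier messages. Let $P'$ be its law under $\mu$ given the receiver's input, the public coins and the earlier messages. Choose either law arbitrarily where it is undefined.

The players publicly sample independent uniform points $(a_i,y_i)\in\mathcal M\times[0,1]$ for $i\ge1$, each with a random label of $2k$ bits.

- The sender takes the first $i^*$ with $y_{i^*}<P(a_{i^*})$ and sends its label. The value $a_{i^*}$ has law $P$.
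- The receiver's *candidates* are the indices $i\le k|\mathcal M|$ with $y_i<2^kP'(a_i)$. The receiver takes the first candidate with the received label, and aborts if there is none.

Consider the ideal run in which the receiver is always told $a_{i^*}$. Its transcript is distributed exactly as in $\Pi$. The real run agrees with it until one of two events occurs.

A *collision* occurs if a candidate other than $i^*$ has the sent label. The expected number of candidates is at most $k2^k$. So on every input, a collision has probability at most $k2^{-k}$ per message.

A *miss* occurs if $i^*$ is not a candidate. Without a collision, a miss causes an abort. A miss requires either $i^*>k|\mathcal M|$, which has probability at most $e^{-k}$, or $\log(P(a_{i^*})/P'(a_{i^*}))>k$. Under $\mu$, the expectations of these logarithms sum to $\mathrm{IC}_\mu(\Pi)$ over the messages. The negative part of each has expectation at most $1$. By Markov's inequality, a miss occurs under $\mu$ with probability at most $(\mathrm{IC}_\mu(\Pi)+q)/k+qe^{-k}$.

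Fix any event $E$ on the public coins and transcript of $\Pi$. Let the last receiver announce acceptance if nobody aborted and the decoded transcript satisfies $E$. With one abort bit per message, this protocol has at most $q+1\le 2q$ messages and at most $m/T$ bits. By Lemma 5.1 and averaging over its coins, its acceptance probabilities under $\mu_z$ and $\mu_\emptyset$ differ by at most $m^{-2}$.

Let $\mu'$ be the one of these two distributions that is not $\mu$. Under $\mu'$, acceptance requires $E$ or a collision in the ideal run. Under $\mu$, the event $E$ implies acceptance, a collision or a miss. Therefore
$$\Pr_\mu[E]-\Pr_{\mu'}[E]\le\frac{\mathrm{IC}_\mu(\Pi)+q}{k}+qe^{-k}+2qk2^{-k}+m^{-2}\le\frac{\mathrm{IC}_\mu(\Pi)+2q}{k}.$$
Maximizing over $E$ proves the theorem. ∎

## 6 Routers from RS Graphs

We prove Theorem 3 in two steps. Number the edges of each $M_j$ by $[r]$.

### 6.1 Long Lines from a Binary Counter

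For $0\le i<2^h$, let $U_i$ be a product of $h$ sets, one for each bit of $i$. The set is $L$ if the bit is $0$, and $R$ if it is $1$.

For $j\in[t]$ and $e\in[r]^h$, define $u_i(j,e)\in U_i$ as follows: its $a$-th coordinate is the endpoint of edge $e_a$ of $M_j$ on the appropriate side. The *counter graph* is the union of the paths
$$u_0(j,e),\ u_1(j,e),\ \dots,\ u_{2^h-1}(j,e),$$
and this path has color $j$.

Paths of one color are vertex-disjoint. From layer $i$ to layer $i+1$, exactly one bit changes from $0$ to $1$, and its coordinate moves along an edge of $M_j$. So every edge determines its color.

**Claim 6.1.** *Every path in the counter graph from $L_j^h\subseteq U_0$ to $R_j^h\subseteq U_{2^h-1}$ is one of the defining paths of color $j$.*

*Proof.* We use induction on $h$, the case $h=0$ being trivial. The coordinate of the most significant bit changes only on the middle edge. There it moves along an RS edge from $L_j$ to $R_j$, which lies in $M_j$ because $M_j$ is induced. So the middle edge belongs to a defining path $u(j,e)$.

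The other $h-1$ coordinates therefore lie in $R_j$ just before the middle edge and in $L_j$ just after it. Delete the most significant coordinate and apply the induction hypothesis to each half. Both halves have color $j$ and meet $u(j,e)$, so they coincide with it. ∎

### 6.2 Covering Almost All of the Last Layer

Let $k=\lceil\log(2/\eta)\rceil$ and $\rho=\lceil k/\alpha\rceil$, so that $k\le\alpha\rho\le2k$. Let $F_j\subseteq R^\rho$ consist of the tuples with between $1$ and $11k$ entries in $R_j$. Its size does not depend on $j$. The fraction of tuples outside $F_j$ is at most
$$(1-\alpha)^\rho+\binom{\rho}{11k}\alpha^{11k}\le e^{-k}+(2e/11)^{11k}\le\eta.$$

Let $W\subseteq(L\cup R)^\rho$ consist of the tuples with at most $11k$ entries in $L$. For $y\in F_j$, obtain $y^{(j)}\in W$ by replacing each entry in $R_j$ with its partner in $M_j$. This map is injective. All entries of $y^{(j)}$ lie in $L_j\cup(R\setminus R_j)$.

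The router has layers $W\times U_i$ for $0\le i<2^h$, followed by $Y=R^\rho\times[r]^h$. For each $j\in[t]$, $y\in F_j$ and $e\in[r]^h$, it has the following line of color $j$:
$$\big(y^{(j)},u_0(j,e)\big),\ \dots,\ \big(y^{(j)},u_{2^h-1}(j,e)\big),\ (y,e).$$

Lines of one color are vertex-disjoint. The last edge also determines its color, since it moves at least one entry along $M_j$. So all lines are edge-disjoint. We have $Y_j=F_j\times[r]^h$, which gives $g\ge(1-\eta)|Y|$.

Now take a path from $X_j$ to $Y_j$. Until its last edge, its $W$-coordinate stays equal to some $y^{(j)}$, which has no entry in $R_j$. Its endpoint does have an entry in $R_j$. The last edge must therefore move that entry from $L$, and hence from $L_j$, along an RS edge. Since $M_j$ is induced, the last edge has color $j$. The counter coordinate of its tail then lies in $R_j^h$, and Claim 6.1 shows that the whole path is a line of color $j$.

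Finally,
$$|W|\le N^\rho\alpha^{-11k}(1+\alpha)^\rho\le N^\rho\alpha^{-11k}e^{2k}.$$
So each layer has at most $\alpha^{-11k-h}e^{2k}|Y|$ vertices, and $N\le|Y|\le N^{\rho+h}$. This proves Theorem 3. ∎

## 7 A Multi-Pass Lower Bound for Matching Size

We now prove Theorem 1. Let $c_0\ge1$, and then $c_1$, be large absolute constants that do not depend on $C$. Set
$$q=2p,\quad T=t^{1/4},\quad\Lambda=\lceil8\kappa/\beta\rceil,\quad d=100q\Lambda^2,\quad D=4d,$$
$$h=\lceil\log(2D+1)\rceil,\qquad\eta=\frac{\alpha}{8c_0pD}.$$
Take the router of Theorem 3, and put $\Gamma=c_1p2^hK^2D/\alpha$.

Both $h$ and $\log(1/\eta)$ are $O(\log C\cdot\log Q)$, with implied constants independent of $C$. Thus $\Gamma=(2/\alpha)^{O(\log C\cdot\log Q)}$, while $1/\varepsilon=(2/\alpha)^{C\log Q}$. For large enough $C$ we get
$$32\Gamma\le1/\varepsilon\le t^{1/C},\qquad4r|Y|^p\le N^{\kappa/4},\qquad T\ge(100d)^4.\tag{3}$$

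Let $b$ be the largest multiple of $4r|Y|^p$ with $\Gamma b^2\le n$, and let $m=b^2$. By (3), $b$ is positive, so $m\ge n/(4\Gamma)$. Every Parity Chasing instance below has size between $N\ge T^4$ and $n\le T^\Lambda$. Theorem 2 therefore applies to all of them.

### 7.1 The Construction

Consider the tree whose nodes at depth $\ell$ are the strings $w\in Y^\ell$, for $0\le\ell\le p$. Each node $w$ will have a vertex set $I_w$ and, for each color $j$, a *demand set* $\Delta_w(j)\subseteq I_w$.

**Bridges.** Take the graph of Fact 4.2 and subdivide every edge. Call $r$ of its sources *ports*. Identify its sinks with $L$, and add the RS edges directed from $L$ to $R$. Then attach a reversed copy of this entire graph along $R$. We call the result a *bridge*. It has $O(N)$ vertices.

For each $j$, choose disjoint paths from the ports to $L_j$. Extend them by $M_j$ and then by their mirror images. Let $B_j$ be the vertex set of these paths. Because edges were subdivided and $M_j$ is induced, $B_j$ induces exactly these $r$ paths. Each of them joins a port to its own mirror image.

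**The core.** Split the rows $[b]$ into groups of size $r$, and give equally many groups to each leaf. For each step $i\in[D]$ and each group, take a bridge whose ports are named by the rows of the group. Replace each of its vertices by a copy of $[b]\times\{0,1\}$.

Every bridge edge becomes an identity matching, except for the edges from $L$ to $R$. Consider the edge of $M_j$ on the path in $B_j$ from port $u$. It carries its own permutation $\sigma$ of $[b]$, together with mask bits $x_v$ if step $i$ has masks (otherwise $x_v=0$). It becomes the matching
$$(v,a)\mapsto(\sigma(v),\,a\oplus x_v).$$

For $i<D$, join vertex $(u',a)$ at mirror port $u$ of step $i$ to vertex $(u,a)$ at port $u'$ of step $i+1$. For each token $(u,v)$, the vertex $(v,0)$ at port $u$ of step $1$ is a *core source*. The vertices $(\cdot,1)$ at the mirror ports of step $D$ are the *core sinks*.

The *table* $Z(w,j)$ consists of all permutations and masks on edges of $M_j$ in the bridges of leaf $w$. Choosing one table at each leaf gives a Parity Chasing instance of size $m$.

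Let $f$ be the number of vertices in the bridges of one leaf. For a leaf $w$, let $I_w$ consist of these vertices and $f$ further vertices that are isolated in the core. Let $\Delta_w(j)$ consist of the vertices that replace bridge vertices outside $B_j$, padded with isolated vertices to size exactly $f$. The core has $n_0=2f|Y|^p$ vertices, and
$$m\le n_0\le c_0Dm/\alpha.\tag{4}$$

**The selector.** Put $f_\ell=g^{p-\ell}f$. For a node $w$ at depth $\ell-1<p$, define
$$I_w=X\times[f_\ell],\qquad\Delta_w(j)=X_j\times[f_\ell].$$
Thus all demand sets at depth $\ell$ have size $f_\ell$.

For $\ell\in[p]$, let $m_\ell=b_\ell^2$ be the smallest size of a Parity Chasing instance with at least $|I_{w'}|$ tokens, where $w'$ has depth $\ell$. Identify each such $I_{w'}$ with a set of tokens. We have $4f_\ell\le m_\ell\le16|I_{w'}|$ and $g^p\ge|Y|^p/2$. Together with $|X|\le K|Y|$, this gives
$$n_0\le|Y|^\ell m_\ell\le16Kn_0.\tag{5}$$

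For each $w\in Y^{\ell-1}$, $j\in[t]$ and $y\in Y$, independently create a *lock of level $\ell$*. It consists of a uniform *secret* $s(w,j,y)\in[t]$ and an instance of size $m_\ell$ drawn from $\mu_z$, where $z$ is the indicator of $\Delta_{wy}(s(w,j,y))$.

Give $w$ its own copy of the router, and replace each vertex outside the last layer by $[b_\ell]^2\times\{0,1\}$. For $x\in X$, join every vertex of $\{x\}\times[f_\ell]\subseteq I_w$ to every vertex $(\tau,0)$ at $x$ for which $\tau$ is a token. The line of color $j$ that ends at $y$ implements the lock $(w,j,y)$:

- Its first $D$ edges perform the steps of the instance, XORing the masks into the extra bit.
- Its next $D$ edges undo the moves of the position and leave the extra bit unchanged.
- Its last edge joins $(\tau,1)$ to the vertex $\tau$ of $I_{wy}$, for each $\tau\in I_{wy}$.
- Any remaining edges are identity matchings.

So token $\tau$ passes along the line to $I_{wy}$ exactly when $\tau\in\Delta_{wy}(s(w,j,y))$. Locks with $y\notin Y_j$ contribute no edges.

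Define the *pointers* by $J(\mathrm{root})=1$ and $J(wy)=s(w,J(w),y)$. The *selector sources* are the vertices of $\Delta_{\mathrm{root}}(1)$. Finally, attach a reversed copy of the selector along the core vertices. The copies of the selector sources are the *selector sinks*.

**The distributions.** Sample the locks. Draw the instance $Z^*=(Z(w,J(w)))_{w\in Y^p}$ from $\mu_{1\cdots1}$ in the **Yes** case, from $\mu_{0\cdots0}$ in the **No** case, and from $\mu_\emptyset$ in the **Null** case. All other tables are independent and uniform.

### 7.2 The Gap in Matching Size

**Lemma 7.1.** *The maximum number of vertex-disjoint paths from sources to sinks is at least $f_0+m/4$ in the Yes case, and at most $f_0+m/8$ in the No case.*

*Proof.* Call the root *good*, and call $wy$ good if $w$ is good and $y\in Y_{J(w)}$. There are exactly $g^p\ge(1-p\eta)|Y|^p$ good leaves. We claim two properties of the selector.

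(a) At each depth, there are vertex-disjoint paths from the selector sources to all vertices of the sets $\Delta_w(J(w))$ with $w$ good.

(b) If $w$ is good, no vertex of $I_w\setminus\Delta_w(J(w))$ is reachable from the selector sources within the selector.

Both hold at the root, and we argue by induction. Let $w$ be good at depth $\ell-1$, and let $j=J(w)$.

For (a), the lines of color $j$ are vertex-disjoint. Each of them receives $f_\ell$ paths. It lets exactly $f_\ell$ tokens through, and these arrive at the demand set $\Delta_{wy}(J(wy))$ of its child.

For (b), a path from $\Delta_w(j)$ to a good child projects to a router path from $X_j$ to $Y_j$. This is a line of color $j$. Lines are edge-disjoint, so the path follows a token of that line's lock and ends in $\Delta_{wy}(J(wy))$.

In the Yes case, the paths in (a) and their mirror images give $f_0$ paths. In the core they use only the sets $\Delta_w(J(w))$. The $m/4$ tokens of $Z^*$ give further disjoint paths through the sets $B_{J(w)}$. These end at core sinks, because all parities are $1$.

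In the No case, delete $\Delta_w(J(w))$ for every good leaf and $I_w$ for every other leaf. By (4), this deletes at most $f_0+p\eta n_0\le f_0+m/8$ vertices. By (b) and its mirror image, no remaining source-to-sink path starts at a selector source or ends at a selector sink. A remaining path from a core source to a core sink stays in the core and within the sets $B_{J(w)}$. It would therefore follow a token of $Z^*$ with parity $1$, and there is no such token. ∎

We use the standard reduction to bipartite matching. Create a left copy of each non-sink vertex and a right copy of each non-source vertex. For each arc $(u,v)$, join the left copy of $u$ to the right copy of $v$ if both exist. Also join the two copies of each of the $n_1$ vertices that are neither sources nor sinks. The maximum matching size is $n_1$ plus the maximum number of disjoint paths.

Let $\mu_0=n_1+f_0+m/4$, and let the two sides have sizes $n_L$ and $n_R$. Add $n_R-\mu_0$ left vertices adjacent to all old right vertices, and $n_L-\mu_0$ right vertices adjacent to all old left vertices. There is now a perfect matching in the Yes case. In the No case, every matching is at least $m/8$ edges short of perfect.

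By (4) and (5), this graph has $O(p2^hK^2n_0)\le\Gamma m\le n$ vertices. Pad it to $n$ vertices with disjoint edges. By (3), the gap satisfies $m/8\ge n/(32\Gamma)\ge\varepsilon n/2$.

### 7.3 The Pointers Stay Hidden

The stream starts with all edges that do not depend on the random choices. Next come the edges of the core tables, and then the edges of the locks of levels $p,p-1,\dots,1$, **in this order**. Each of these $p+1$ portions has two *segments*: first the edges determined by Alice's steps, then those determined by Bob's. Mirror edges go with their originals.

Fix a deterministic $p$-pass algorithm with $S=\lfloor nt^{1/4}\rfloor$ bits of memory. Note that $S\ge m\ge t$. Throughout this subsection we work in the Null case.

Let $H_\ell$ denote all locks of level $\ell$, including their secrets, and let $Z$ denote all tables. Then $H_1,\dots,H_p,Z$ are independent.

Let $\mathsf M_\ell$ list the memory states at the ends of all segments that are read before level $\ell$ is reached in pass $\ell$. By the rectangle property, $H_1,\dots,H_p,Z$ remain independent given $\mathsf M_\ell$. Write $\mathcal U$ for the uniform law on $[t]$, and put
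$$\delta=\frac{128q^2TS}{tm}.$$

**Claim 7.2.** *Let $2\le\ell\le p$. For a lock $i$ of level $\ell$ with secret $s_i$, let $\theta(i)=\|(s_i\mid\mathsf M_{\ell-1})-\mathcal U\|$. Then $\mathbb E\,\theta(i)\le\delta$ for a uniformly random $i$.*

*Proof.* Treat all inputs other than $H_\ell$ as public coins. The memory states after the segments of level $\ell$ form a two-party protocol $\Pi$ with at most $q$ messages of $S$ bits each. Its coins and transcript determine $\mathsf M_{\ell-1}$.

Fix the secrets of all $t|Y|^\ell$ locks of this level. Apply Fact 4.3, and then apply Theorem 2 to each $\Pi^i$. Replacing the instance of lock $i$ by one from $\mu_\emptyset$ changes the law of $\mathsf M_{\ell-1}$ by some distance $\epsilon_i$, and the average of $\epsilon_i$ over $i$ is at most
$$\frac{16qT}{m_\ell}\Big(\frac{2qS}{t|Y|^\ell}+2q\Big)\le\frac\delta2.$$
Here we used $|Y|^\ell m_\ell\ge m$, $m_\ell\ge t$ and $S\ge m$.

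After the replacement, the law of $\mathsf M_{\ell-1}$ does not depend on $s_i$. Averaging over the secrets, $(s_i,\mathsf M_{\ell-1})$ is thus within $\mathbb E\,\epsilon_i$ of a product law whose first factor is $\mathcal U$. It is then within $2\,\mathbb E\,\epsilon_i$ of the product of its own marginals. The latter distance equals $\mathbb E\,\theta(i)$. ∎

**Lemma 7.3.** *For $\ell\in[p]$, let $\delta_\ell=\mathbb E\,\|(J(w)\mid\mathsf M_\ell)-\mathcal U\|$, where $w$ is uniform in $Y^\ell$. Then $\delta_\ell\le(\ell-1)\delta$.*

*Proof.* We have $\delta_1=0$, because $\mathsf M_1$ is independent of $H_1$.

Let $\ell\ge2$. By the order of the stream, no segment of level $\ell$ is read between the end of $\mathsf M_{\ell-1}$ and the end of $\mathsf M_\ell$. So $\mathsf M_\ell$ is a function of $\mathsf M_{\ell-1}$ and the inputs other than $H_\ell$. By convexity, conditioning on all of these in place of $\mathsf M_\ell$ can only increase the expected distance.

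This conditioning fixes $J(w)$ for all $w\in Y^{\ell-1}$. By conditional independence, it leaves $H_\ell$ with its law given $\mathsf M_{\ell-1}$. Since $J(wy)=s(w,J(w),y)$, for uniform $w,y,j$ we get
$$\delta_\ell\le\mathbb E\,\theta(w,J(w),y)\le\mathbb E\,\theta(w,j,y)+\delta_{\ell-1}\le\delta+\delta_{\ell-1}.$$
The middle inequality holds because $\theta$ is determined by $\mathsf M_{\ell-1}$ and takes values in $[0,1]$. ∎

**Lemma 7.4.** *With $H=(H_1,\dots,H_p)$, we have*
$$I(Z^*;\mathsf M_p\mid H)\le qS/t+p\delta\cdot Dm\log m.$$

*Proof.* Let $\zeta$ be the entropy of one table, so that $|Y|^p\zeta\le Dm\log m$. Order the pairs $(w,j)$ lexicographically. For each value $\pi$ of $\mathsf M_p$, define
$$\iota(w,j)=\zeta-\mathbb H\big(Z(w,j)\mid Z_{<(w,j)},\,\mathsf M_p=\pi\big)\in[0,\zeta].$$
Given $H$, the list $\mathsf M_p$ is determined by the $q$ states after the core segments. Since $Z$ is independent of $H$,
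$$\mathbb E\sum_{w,j}\iota(w,j)=I(Z;\mathsf M_p)\le I(Z;\mathsf M_p\mid H)\le qS.$$

Given $\mathsf M_p$, conditioning on $H$ fixes the pointers and does not change the law of $Z$. By the chain rule, and because conditioning reduces entropy, $Z^*$ then has entropy at least $\sum_w(\zeta-\iota(w,J(w)))$. Therefore
$$I(Z^*;\mathsf M_p\mid H)\le\mathbb E\sum_w\iota(w,J(w))\le\frac{qS}t+\delta_p|Y|^p\zeta.$$
The last step replaces each $J(w)$ by a uniform color. Lemma 7.3 completes the proof. ∎

### 7.4 Concluding the Proof

Consider the following protocol for Parity Chasing of size $m$. Alice and Bob publicly sample $H$. They place their input in the tables $Z(w,J(w))$ and privately sample their shares of all other tables. They then simulate the algorithm, sending the memory state after each core segment.

This protocol has $q$ messages, and its coins and transcript determine the algorithm's output. Inputs from $\mu_{1\cdots1}$, $\mu_{0\cdots0}$ and $\mu_\emptyset$ produce exactly the Yes, No and Null distributions. Its information cost under $\mu_\emptyset$ is at most $2I(Z^*;\mathsf M_p\mid H)$.

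By Theorem 2 and Lemma 7.4, the output law in each of the Yes and No cases differs from that in the Null case by at most
$$\frac{16qT}{m}\Big(\frac{2qS}{t}+2p\delta Dm\log m+2q\Big)=O\Big(q^4D\log m\cdot\frac{T^2S}{tm}\Big).$$
We have $T^2=t^{1/2}$, $S\le4\Gamma mt^{1/4}$ and $\log m\le\Lambda\log t$. By (3), each of $q,D,\Lambda,\Gamma$ is at most $t^{1/C}$. So the distance is $O(t^{7/C-1/4}\log t)$. Since $t\ge2^C$, this is below $1/10$ for large $C$.

Thus the acceptance probabilities of any deterministic algorithm with $S$ bits differ by at most $1/5$ between the Yes and No cases. Averaging over random bits gives the same bound for randomized algorithms. Success probability $2/3$ requires a difference of at least $1/3$. This proves Theorem 1. ∎
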